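\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\CV}{\mathscr{CV}}
\newcommand{\ep}{\epsilon}
\newcommand{\bsig}{\bar\sigma}
\DeclareMathOperator{\Hess}{Hess}

\title[Arithmetic length spectra in negative curvature]{Riemannian metric structures on free groups and negatively curved manifolds with arithmetic length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

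\begin{document}

\begin{abstract}
We prove that the marked length spectrum of any finite trivalent metric graph is the marked length spectrum of a convex cocompact Riemannian $3$-manifold, with negative curvature pinched as tightly as we wish. In higher dimensions we realize all of Outer space. This answers in the negative the non-arithmeticity problem for length spectra: in every dimension at least $3$ there is a non-elementary manifold of pinched negative curvature whose geodesic flow is not topologically mixing on its non-wandering set. We also prove that no such example has large critical exponent.
\end{abstract}

\maketitle

\section{Introduction}

Fix a non-elementary hyperbolic group $\G$. Its space of \emph{metric structures} $\scrD_\G$ consists of the left-invariant hyperbolic pseudo metrics on $\G$ in the quasi-isometry class of the word metrics, taken up to scaling and bounded additive error \cite{furman,reyes,CR}. A metric structure is determined by its marked length spectrum. Thus $\scrD_\G$ allows us to compare geometries of very different origin.

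We call a metric structure \emph{Riemannian of dimension $n$} if it is induced by a convex cocompact action on a complete, simply connected, smooth Riemannian $n$-manifold of pinched negative curvature. At the other extreme are the combinatorial structures, such as word metrics and, for the free group $F_N$, the marked metric graphs that form Outer space $\CV(F_N)\subset\scrD_{F_N}$. Our main result is that metric graphs are Riemannian.

\begin{theorem}\label{thm.main}
For every $n\geq 3$ and $0<\ep<1$ there is $L_0>0$ with the following property. Let $G$ be a finite connected metric graph whose edges have length at least $L_0$ and whose vertices have valence between $3$ and $(n+3)/2$. Then there are a convex cocompact hyperbolic $n$-manifold $(M,g_0)$, an isomorphism $\pi_1(M)\cong\pi_1(G)$, and a function $\phi\in C^\infty_c(M)$ with $\|\phi\|_{C^2}\leq\ep$, such that the complete metric $g=(1+\phi)g_0$ satisfies:
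\begin{itemize}
\item[$i)$] its sectional curvatures lie in $[-1-\ep,-1+\ep]$; and
\item[$ii)$] for each non-trivial conjugacy class, the closed geodesic of $(M,g)$ and the reduced loop of $G$ that represent it have the same length.
\end{itemize}
\end{theorem}

The content of the theorem is the exact equality in $ii)$. Classical Schottky groups give it up to a small multiplicative error. For trivalent graphs the theorem applies in every dimension $n\geq3$.

\subsection{The non-arithmeticity problem}
Let $M=\G\backslash X$ be a complete manifold of pinched negative curvature with non-elementary fundamental group. Its length spectrum is \emph{arithmetic} if the lengths of all closed geodesics lie in $c\Z$ for some $c>0$. Dal'bo proved that the spectrum is non-arithmetic if and only if the geodesic flow is topologically mixing on its non-wandering set \cite{dalbo00}. Non-arithmeticity is the standing hypothesis in the mixing theorem of Babillot \cite{babillot}, and in the counting and equidistribution theorems of Roblin \cite{roblin} and of Paulin, Pollicott and Schapira \cite{PPS}.

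This hypothesis has been expected to hold for every such $M$; see \cite{dalbo00} and \cite[Ch.~8]{PPS} for discussions of the problem. It is known to hold when
\begin{itemize}
\item $M$ is a surface \cite{dalbo99};
\item $\G$ contains a parabolic element \cite{DP};
\item the limit set is not totally disconnected \cite{bourdon,dalbo00}; or
\item $M$ is locally symmetric \cite{kim}.
\end{itemize}
Outside the class of finite-dimensional manifolds it fails for simplicial trees, and for the actions on infinite-dimensional hyperbolic space that Burger, Iozzi and Monod build from trees \cite{BIM}. To our knowledge the problem for manifolds has remained open in every dimension at least $3$. Theorem \ref{thm.main} settles it.

\begin{theorem}\label{thm.arithmetic}
For every $n\geq3$ and $\ep>0$ there is a complete, convex cocompact, smooth Riemannian $n$-manifold with fundamental group $F_2$ and sectional curvatures in $[-1-\ep,-1]$ whose length spectrum is arithmetic. For this manifold:
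\begin{enumerate}
\item the geodesic flow is not topologically mixing on its non-wandering set;
\item the Bowen--Margulis measure is not mixing; and
\item the number of primitive closed geodesics of length at most $t$ is not asymptotic to $Ce^{\delta t}/t$ for any $C,\delta>0$.
\end{enumerate}
\end{theorem}

By the results listed above, the dimension cannot be lowered and $\ep$ cannot be taken to be $0$.

\subsection{Riemannian points in the space of metric structures}
Theorem \ref{thm.main} has the following consequences for $\scrD_\G$.

\begin{corollary}\label{cor.outer}
Let $N\geq2$. Every point of $\CV(F_N)$ is Riemannian of dimension $4N-3$. The points given by trivalent graphs, which form an open dense subset, are Riemannian of dimension $3$.
\end{corollary}

\begin{corollary}\label{cor.word}
A torsion-free non-elementary hyperbolic group has a word metric whose metric structure is Riemannian if and only if it is free.
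\end{corollary}

The ``only if'' direction of Corollary \ref{cor.word} follows from known results. The new part is the converse.

\subsection{Zeta functions}
The Ruelle zeta function of a convex cocompact manifold is $\zeta(s)=\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1}$, where $\gamma$ runs over the primitive oriented closed geodesics. Its abscissa of convergence is the critical exponent $\delta$. In constant curvature, Naud \cite{naud} and Stoyanov \cite{stoyanov} proved that $\delta$ is the only pole in some half-plane $\operatorname{Re}s>\delta-\eta$ with $\eta>0$. This fails in variable curvature, even when the flow is mixing.

\begin{corollary}\label{cor.zeta}
For every $n\geq3$ and $\ep>0$ there is a convex cocompact $n$-manifold with sectional curvatures in $[-1-\ep,-1]$ and non-arithmetic length spectrum, whose zeta function is meromorphic on $\mathbb{C}$ and has poles $s_j$ with $\operatorname{Re}s_j\to\delta$ and $\operatorname{Im}s_j\to\infty$.
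\end{corollary}

\subsection{Groups with large critical exponent}
The examples of Theorem \ref{thm.arithmetic} have small critical exponent. Our last result shows that some restriction of this kind is necessary, and adds a case to the list above.

\begin{theorem}\label{thm.large}
Let $X$ be a complete, simply connected $n$-manifold with sectional curvatures in $[-\kappa^2,-1]$, where $\kappa\geq1$. Let $\G$ be a non-elementary, torsion-free, discrete group of isometries of $X$. If its critical exponent satisfies
\[
\delta>\frac{\kappa(n-1)}{2},
\]
then the length spectrum of $\G\backslash X$ is non-arithmetic.
\end{theorem}

\subsection{The method}
The usual proofs of non-arithmeticity look for a small quadrilateral, with sides in stable and unstable leaves, that has non-zero symplectic area. When the limit set is a Cantor set, only some stable and unstable directions are available, and these might be symplectically orthogonal. This difficulty is well known. It is excluded by a non-degeneracy hypothesis in Stoyanov's work \cite{stoyanov}, and it resembles the pair of orthogonal lines that obstructs the fractal uncertainty principle in higher dimensions \cite{dyatlov}. We show that it occurs for a geodesic flow.

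We assemble a Schottky manifold from one block for each vertex of $G$, joined by one long neck for each edge. Each neck carries an explicit function with unit gradient and saddle-shaped level sets. Its gradient lines are geodesics which spread in one half of the transverse directions and converge in the orthogonal half. Inside a block we join the functions of two necks by rotating the saddle slowly through a right angle. The resulting function has unit gradient for a conformal metric that is $C^2$-close to the hyperbolic one. A fixed point argument then shows that every closed geodesic is a gradient line of these functions, so that its length can be read off exactly. Changing the Jacobi equation by a perturbation in a thin tube is a classical device \cite{KT,CP}. Here finitely many such perturbations control all closed geodesics at once.

Section \ref{sec.prelim} collects background. We introduce the saddle function in Section \ref{sec.saddle} and construct the blocks in Section \ref{sec.blocks}. Section \ref{sec.realization} contains the proofs of Theorem \ref{thm.main} and its consequences. Theorem \ref{thm.large} is proved in Section \ref{sec.large}, and Section \ref{sec.questions} lists some questions.

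\section{Preliminaries}\label{sec.prelim}

\subsection{Negatively curved manifolds and metric structures}
Let $X$ be a complete, simply connected manifold of pinched negative curvature. An isometric action of a finitely generated group $\G$ on $X$ is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings. In that case $d(\gamma,\gamma')=d_X(\gamma p,\gamma'p)$ represents a point of $\scrD_\G$, which does not depend on $p\in X$.

Suppose that $\G$ is torsion-free. A non-trivial free homotopy class in $\G\backslash X$ contains at most one closed geodesic. The length of this geodesic is the stable translation length $\ell_d[\gamma]=\lim_j d(1,\gamma^j)/j$ of the corresponding conjugacy class. In the same way, a finite metric graph $G$ gives a metric structure on $\pi_1(G)$, whose stable translation lengths are the lengths of reduced loops. If $d$ and $d_*$ represent points of $\scrD_\G$ and $\ell_d=\ell_{d_*}$, then $|d-d_*|$ is bounded; see \cite{furman} or \cite[Thm.~1.1]{CR}.

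\subsection{Distance functions}
A smooth function $f$ on an open subset of a Riemannian manifold is a \emph{distance function} if $|\nabla f|=1$. Then $\nabla_{\nabla f}\nabla f=\frac12\nabla|\nabla f|^2=0$. So the gradient lines of $f$ are unit speed geodesics, along which $f$ increases at unit rate. Any function $f$ without critical points on a manifold with metric $g_0$ is a distance function for the conformal metric $|\nabla f|^2g_0$.

From now on $g_0$ has constant curvature $-1$. In Sections \ref{sec.prelim}--\ref{sec.realization}, gradients and Hessians refer to $g_0$ unless we say otherwise, and
\[
\|\phi\|_{C^2}=\sup\left(|\phi|+|\nabla\phi|+\|\Hess\phi\|\right).
\]
By the formula for a conformal change of metric, the sectional curvatures of $(1+\phi)g_0$ are $-1+O(\|\phi\|_{C^2})$ as $\|\phi\|_{C^2}\to0$.

Our Busemann functions \emph{increase} towards their ideal point. In hyperbolic space the Hessian of a Busemann function is thus $-I$ on the orthogonal complement of its gradient.

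\subsection{Fermi coordinates}
Let $c$ be a complete unit speed geodesic in $\Hy^n$. A parallel orthonormal frame identifies its normal spaces with $\R^{n-1}$. The normal exponential map then gives global coordinates $(t,z)\in\R\times\R^{n-1}$. We say that a smooth function $f$ is \emph{adapted} to $c$ if $f(c(t))=t$ and $\nabla f(c(t))=c'(t)$ for all $t$. In that case we write $S_f(t)$ for the symmetric matrix of $\Hess f$ on the normal space at $c(t)$.

\begin{lemma}\label{lem.fermi}
If $f$ is adapted to $c$ and $S=S_f$, then
\[
|\nabla f|^2=1+\langle(S'+S^2-I)z,z\rangle+O(|z|^3),
\]
locally uniformly in $t$. In particular, $S'=I-S^2$ if $f$ is a distance function.
\end{lemma}

\begin{proof}
We have $f=t+\frac12\langle S(t)z,z\rangle+O(|z|^3)$ and
\[
g_0=\cosh^2|z|\,dt^2+\sum_{i,j}(\delta_{ij}+O(|z|^2))\,dz_i\,dz_j.
\]
Hence $|\nabla f|^2=(1-|z|^2)(1+\langle S'z,z\rangle)+|Sz|^2+O(|z|^3)$.
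\end{proof}

\section{A saddle-shaped distance function}\label{sec.saddle}

Fix $k\geq1$ and consider the upper half-space model
\[
\Hy^{2k+1}=\{(a,b,h)\in\R^k\times\R^k\times(0,\infty)\},\qquad g_0=h^{-2}(|da|^2+|db|^2+dh^2).
\]
The subspaces $P^+=\{a=0\}$ and $P^-=\{b=0\}$ are totally geodesic of dimension $k+1$. Define $\rho,q>0$ by $\rho^2=|a|^2+|b|^2+h^2$ and $q^2=|b|^2+h^2$, and set
\begin{equation}\label{eq.model}
x=\frac{a}{\rho^2},\qquad y=\frac{\rho^2}{q^2}\,b,\qquad u=\log\frac{h\rho^2}{q^2},\qquad r=\log\rho.
\end{equation}
Recall that $\log h$ and $\log(h/\rho^2)$ are Busemann functions for $\infty$ and $0$ respectively.

\begin{lemma}\label{lem.model}
The functions in \eqref{eq.model} have the following properties.
\begin{enumerate}
\item The map $(x,y,u):\Hy^{2k+1}\to\R^k\times\R^k\times\R$ is a diffeomorphism.
\item The function $u$ is a distance function. Along its gradient lines, $x$ and $y$ are constant and $r$ is strictly increasing.
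\item Composition with the dilation by $e^{-L}$ changes $(x,y,u,r)$ into $(e^Lx,e^{-L}y,u-L,r-L)$.
\item On $P^+$ we have $u=\log h$, and $\Hess u=(2h^2/\rho^2-1)I$ on the normal space of $P^+$. On $P^-$ we have $-u=\log(h/\rho^2)$, and $\Hess(-u)=I$ on the normal space of $P^-$. In both cases the Hessian has no mixed tangential-normal terms.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $(x,y,u)$, put $W=|y|^2+e^{2u}$ and $Z=1+|x|^2W$. Substitution shows that $(a,b,h)=Z^{-1}(Wx,y,e^u)$ is a two-sided inverse for the map in (1), with $\rho^2=W/Z$ and $q^2=W/Z^2$.

For (2), the Euclidean gradient of $u$ is
\[
V=\frac{(0,0,1)}{h}+\frac{2(a,b,h)}{\rho^2}-\frac{2(0,b,h)}{q^2}.
\]
Its squared Euclidean norm is
\[
\frac1{h^2}+\frac4{\rho^2}+\frac4{q^2}+\frac4{\rho^2}-\frac4{q^2}-\frac8{\rho^2}=\frac1{h^2},
\]
so $\nabla u=h^2V$ has hyperbolic norm $1$. Differentiating along $V$ gives
\[
V(\rho^2)=2,\quad V(q^2)=\frac{4q^2}{\rho^2}-2,\quad V(a)=\frac{2a}{\rho^2},\quad V(b)=\Big(\frac2{\rho^2}-\frac2{q^2}\Big)b.
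\]
In particular $V(\log(\rho^2/q^2))=2/q^2-2/\rho^2$. It follows that $V(x)=V(y)=0$ and $V(r)>0$.

Item (3) and the values of $u$ on $P^\pm$ are immediate from \eqref{eq.model}. The isometries $a\mapsto-a$ and $b\mapsto-b$ preserve $u$, so the mixed terms in (4) vanish. For horizontal coordinates $w_i,w_j$ we have
\[
\Hess u\,(h\partial_{w_i},h\partial_{w_j})=h^2\partial_{w_i}\partial_{w_j}u-\delta_{ij}\,h\,\partial_hu.
\]
On $P^+$, in the directions $a_i,a_j$, this equals $(2h^2/\rho^2-1)\delta_{ij}$. On $P^-$, in the directions $b_i,b_j$, it equals $\big((2h^2/\rho^2-2)-(2h^2/\rho^2-1)\big)\delta_{ij}=-\delta_{ij}$.
\end{proof}

\section{Vertex blocks}\label{sec.blocks}

In this section $G$ is a finite connected graph with valences between $3$ and $k+2$. We denote oriented edges by $\sigma,\tau$, the reverse of $\sigma$ by $\bsig$, and the set of oriented edges starting at a vertex $v$ by $\mathcal E_v$. In each pair $\{\sigma,\bsig\}$ we call one edge positive and the other negative.

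\subsection{Coordinates attached to an edge}
Fix a totally geodesic subspace $\Pi\subset\Hy^{2k+1}$ of dimension $k+1$, and a regular ideal simplex in $\Pi$ with $k+2$ vertices. Its edges are pairwise disjoint geodesics, as one sees in the Klein model.

For each vertex $p$ of the simplex take the Busemann function $\beta_p$ on $\Hy^{2k+1}$ that vanishes at the center of the simplex. The sum $\beta_p+\beta_{p'}$ is constant on the geodesic from $p$ to $p'$, and by symmetry this constant is the same for all pairs. After adding a common constant to the functions $\beta_p$, we have
\begin{equation}\label{eq.tangent}
\beta_p+\beta_{p'}=0\quad\text{on the geodesic from $p$ to $p'$, for all }p\neq p'.
\end{equation}
For each $p$ we also fix two isometries $\iota_p^+$ and $\iota_p^-$ of $\Hy^{2k+1}$, which carry the triple $(\Pi,p,\beta_p)$ to $(P^+,\infty,\log h)$ and to $(P^-,0,\log(h/\rho^2))$ respectively.

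For each vertex $v$ of $G$ let $H_v$ be a copy of $\Hy^{2k+1}$ with these data. Assign distinct vertices $p_\sigma$ of the simplex to the edges $\sigma\in\mathcal E_v$, and write $\beta_\sigma=\beta_{p_\sigma}$. Define functions on $H_v$ by
\[
(x_\sigma,y_\sigma,u_\sigma,r_\sigma)=
\begin{cases}
(x,y,u,r)\circ\iota^+_{p_\sigma}&\text{if $\sigma$ is positive,}\\
(y,x,-u,-r)\circ\iota^-_{p_\sigma}&\text{if $\sigma$ is negative.}
\end{cases}
\]
For fixed $k$ only finitely many configurations of functions on $H_v$ can arise, whatever $G$ and $v$ are. Lemma \ref{lem.model} gives the following properties, for edges of either sign.

\begin{itemize}
\item[(A)] The functions $(x_\sigma,y_\sigma,u_\sigma)$ are global coordinates on $H_v$, and $u_\sigma$ is a distance function. Its gradient lines are the lines on which $x_\sigma$ and $y_\sigma$ are constant, and $r_\sigma$ is strictly increasing along them.
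\item[(B)] We have $\Pi=\{x_\sigma=0\}$, and $u_\sigma=\beta_\sigma$ on $\Pi$.
\item[(C)] Let $c$ be a geodesic in $\Pi$ with one endpoint at $p_\sigma$. Its normal bundle has a parallel splitting $E\oplus E^\perp$, where $E$ is tangent to $\Pi$, and both summands have rank $k$. As we approach $p_\sigma$ along $c$, the restriction of $\Hess u_\sigma$ to $E\oplus E^\perp$ converges to
\[
\Theta=(-I)\oplus I.
\]
\item[(D)] The sets $\{r_\sigma\geq s\}$ are half-spaces. Their closures in $H_v\cup\partial H_v$ are neighborhoods of $p_\sigma$, and they shrink to $p_\sigma$ as $s\to\infty$.
\end{itemize}
In (C), the block on $E$ is $-I$ by (B), since $\Pi$ is totally geodesic. The other blocks are given by Lemma \ref{lem.model} (4), where $h/\rho\to1$ along a vertical geodesic.

Suppose that $\sigma$ is a positive edge from $v$ to $w$, and let $L>0$. Define an isometry $A_\sigma:H_v\to H_w$ by applying $\iota^+_{p_\sigma}$, then the dilation by $e^{-L}$, and then $(\iota^-_{p_{\bsig}})^{-1}$. Put $A_{\bsig}=A_\sigma^{-1}$. By Lemma \ref{lem.model} (3),
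\begin{equation}\label{eq.gluing}
\begin{aligned}
x_{\bsig}\circ A_\sigma&=e^{-L}y_\sigma,&\qquad y_{\bsig}\circ A_\sigma&=e^{L}x_\sigma,\\
u_{\bsig}\circ A_\sigma&=L-u_\sigma,& r_{\bsig}\circ A_\sigma&=L-r_\sigma.
\end{aligned}
\end{equation}
These relations are symmetric in $\sigma$ and $\bsig$, so they also hold for negative edges.

\subsection{Rotating the saddle}
For distinct $\sigma,\tau\in\mathcal E_v$ let $c=c_{\sigma\tau}$ be the geodesic from $p_\sigma$ to $p_\tau$, parametrized so that $\beta_\tau(c(t))=t$. By \eqref{eq.tangent} and (B), the functions $-u_\sigma$ and $u_\tau$ both take the value $t$ at $c(t)$. Since they are distance functions, they are adapted to $c$. The next lemma joins them. We use Fermi coordinates $(t,z)$ along $c$.

\begin{lemma}\label{lem.rotation}
For every $\ep_1>0$ there are $T>0$ and a smooth function $f$ on $H_v$, adapted to $c$, such that $S=S_f$ and $f$ satisfy:
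\begin{enumerate}
\item $f=-u_\sigma$ on $\{t\leq-T-1\}$ and $f=u_\tau$ on $\{t\geq T+1\}$;
\item $\|S'+S^2-I\|\leq\ep_1$ on $\R$; and
\item if $R\geq T$ and $J:\R\to\R^{2k}$ solves $J'=SJ$ with $J(-R)\in E$ and $J(R)\in E$, then $J=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f_-=-u_\sigma$, $f_+=u_\tau$ and $S_\pm=S_{f_\pm}$. By (C) we have $S_\pm(t)\to\pm\Theta$ as $t\to\pm\infty$. By Lemma \ref{lem.fermi}, $S_\pm'=I-S_\pm^2$ tends to $0$ in the same limits.

Since $\dim E=\dim E^\perp$, there is a path of rotations that starts at the identity and ends at a rotation exchanging $E$ and $E^\perp$. Conjugating $\Theta$ by this path, we get a smooth family of symmetric matrices $Q(s)$ with $Q(s)^2=I$, such that $Q(s)=-\Theta$ for $s\leq-1$ and $Q(s)=\Theta$ for $s\geq1$. Set
\[
Q_T(t)=Q(t/T),\qquad f_0(t,z)=t+\tfrac12\langle Q_T(t)z,z\rangle.
\]
Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_\pm(t)=\chi(\pm t-T)$ and
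\[
f=f_0+\chi_+\cdot(f_+-f_0)+\chi_-\cdot(f_--f_0).
\]
This function is adapted to $c$ and satisfies (1). Moreover,
\[
S=Q_T+\chi_+\cdot(S_+-\Theta)+\chi_-\cdot(S_-+\Theta).
\]
Hence $S-Q_T$, $S'$ and $Q_T'$ tend to $0$ uniformly on $\R$ as $T\to\infty$. As $Q_T^2=I$, property (2) holds for large $T$.

If $J'=SJ$ and $T$ is large, then
\[
\frac{d}{dt}\langle Q_TJ,J\rangle=2|J|^2+2\langle Q_TJ,(S-Q_T)J\rangle+\langle Q_T'J,J\rangle\geq|J|^2.
\]
Under the assumptions of (3), the quantity $\langle Q_TJ,J\rangle$ equals $|J(-R)|^2\geq0$ at time $-R$, and equals $-|J(R)|^2\leq0$ at time $R$. This forces $J=0$.
\end{proof}

\begin{lemma}\label{lem.cutoff}
There is a constant $C$, depending only on $k$, with the following property. Let $f$ and $T$ be given by Lemma \ref{lem.rotation}, and let $\mathcal U$ be a neighborhood of $c([-T-1,T+1])$. Then there is $\phi\in C_c^\infty(\mathcal U)$ with $\|\phi\|_{C^2}\leq C\ep_1$ such that $1+\phi=|\nabla f|^2$ on a neighborhood of $c(\R)$.
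\end{lemma}

\begin{proof}
The function $\psi=|\nabla f|^2-1$ vanishes for $|t|\geq T+1$. By Lemma \ref{lem.fermi}, it is the sum of $\langle(S'+S^2-I)z,z\rangle$ and a smooth function that is $O(|z|^3)$. Fix a smooth function $\vartheta$ on $\R^{2k}$ that is supported in the unit ball and equals $1$ near $0$. For small $\lambda>0$ let
\[
\phi(t,z)=\vartheta(z/\lambda)\,\psi(t,z).
\]
By the product rule, the second derivatives of $\phi$ in the variables $z$ are bounded by $C_0\ep_1+O(\lambda)$, where $C_0$ depends only on $\vartheta$. The function $\phi$ and its other partial derivatives of order at most two are $O(\lambda)$. The implied constants depend on $f$ but not on $\lambda$.

On $\{|z|\leq1\}$ the coordinate $C^2$ norm is comparable to $\|\cdot\|_{C^2}$, with constants depending only on $k$, because translations in $t$ are isometries. Taking $\lambda$ small proves the lemma.
\end{proof}

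\subsection{Geodesics through a block}
The next proposition provides geodesics that enter a block along a gradient line of $-u_\sigma$ and leave it along a gradient line of $u_\tau$. We can prescribe $x_\sigma$ at the entrance and $x_\tau$ at the exit, and the length does not depend on these values.

\begin{proposition}\label{prop.block}
Let $0<\ep<1$. There are numbers $s_0,R>0$ and a closed ball $B\subset\R^k$ of positive radius centered at $0$ such that the following holds. For each vertex $v$ there is $\phi_v\in C_c^\infty(H_v)$ with $\|\phi_v\|_{C^2}\leq\ep$ such that:
\begin{enumerate}
\item the half-spaces $\{r_\sigma\geq s_0\}$, for $\sigma\in\mathcal E_v$, miss the support of $\phi_v$ and have pairwise disjoint closures in $H_v\cup\partial H_v$.
\end{enumerate}
Moreover, for distinct $\sigma,\tau\in\mathcal E_v$ and $(\xi,\eta)\in B\times B$ there is a unit speed geodesic $\gamma^{\xi,\eta}_{\sigma\tau}:[-R,R]\to H_v$ of the metric $g_v=(1+\phi_v)g_0$, depending continuously on $(\xi,\eta)$, such that:
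\begin{enumerate}
\setcounter{enumi}{1}
\item at time $-R$ we have $r_\sigma>s_0$, $u_\sigma=R$ and $x_\sigma=\xi$, and the velocity is $-\nabla u_\sigma$; and
\item at time $R$ we have $r_\tau>s_0$, $u_\tau=R$ and $x_\tau=\eta$, and the velocity is $\nabla u_\tau$.
\end{enumerate}
All these objects can be chosen from a finite list that depends only on $k$ and $\ep$.
\end{proposition}

\begin{proof}
We treat the finitely many possible configurations on $H_v$ simultaneously, which will give the last assertion.

For each unordered pair of distinct edges in $\mathcal E_v$, choose an order $(\sigma,\tau)$. Apply Lemmas \ref{lem.rotation} and \ref{lem.cutoff} with $\ep_1=\ep/C$ to obtain $f_{\sigma\tau}$, $T_{\sigma\tau}$ and $\phi_{\sigma\tau}$. The geodesics $c_{\sigma\tau}$ of different pairs are disjoint closed sets. So we can arrange that the supports of the functions $\phi_{\sigma\tau}$ are pairwise disjoint, and that each support misses the geodesics of all the other pairs. Let $\phi_v$ be the sum of these functions. Then $\|\phi_v\|_{C^2}\leq\ep$, and $f_{\sigma\tau}$ is a distance function for $g_v$ on a neighborhood of $c_{\sigma\tau}(\R)$.

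By (D) we can choose $s_0$ so that (1) holds. We can then choose $R>\max T_{\sigma\tau}+1$ so that, for all pairs,
\[
r_\sigma(c_{\sigma\tau}(-R))>s_0\quad\text{and}\quad r_\tau(c_{\sigma\tau}(R))>s_0.
\]

Fix a pair, and write $f=f_{\sigma\tau}$, $c=c_{\sigma\tau}$ and $S=S_f$. Near $c$, the gradient of $f$ for $g_v$ is $\nabla f/|\nabla f|^2$. In Fermi coordinates this vector field is
\begin{equation}\label{eq.field}
\big(1,S(t)z\big)+O(|z|^2).
\end{equation}
For $w$ near $c(0)$ in the hypersurface $\{f=0\}$, let $\gamma_w:[-R,R]\to H_v$ be its integral curve with $\gamma_w(0)=w$. This curve stays close to $c$. Hence it is a unit speed geodesic for $g_v$, and $f(\gamma_w(t))=t$. Near its endpoints we have $g_v=g_0$, and $f$ equals $-u_\sigma$ and $u_\tau$ respectively. So $\gamma_w$ satisfies (2) and (3), with $(\xi,\eta)$ equal to
\[
\Psi(w)=\big(x_\sigma(\gamma_w(-R)),\,x_\tau(\gamma_w(R))\big)\in\R^k\times\R^k.
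\]

By (B) we have $\Psi(c(0))=(0,0)$. We claim that $\Psi$ is a local diffeomorphism at $c(0)$. A tangent vector to $\{f=0\}$ at $c(0)$ determines a variation field $J$ along $c$. This field is normal to $c$ because $f(\gamma_w(t))=t$, and it solves $J'=SJ$ by \eqref{eq.field}. By (A) and (B), at points of $\Pi$ the kernels of $dx_\sigma$ and $dx_\tau$ both equal $T\Pi$. Thus, if the vector lies in the kernel of $d\Psi$, then $J(-R)$ and $J(R)$ belong to $E$. Lemma \ref{lem.rotation} (3) gives $J=0$. Since $\{f=0\}$ has dimension $2k$, the claim follows.

For $B$ small enough we can therefore define $\gamma^{\xi,\eta}_{\sigma\tau}=\gamma_{\Psi^{-1}(\xi,\eta)}$. For the opposite order we put $\gamma^{\eta,\xi}_{\tau\sigma}(t)=\gamma^{\xi,\eta}_{\sigma\tau}(-t)$.
\end{proof}

\section{Realizing metric graphs}\label{sec.realization}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm.main}]
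Suppose first that $n=2k+1$, so that the valences are at most $k+2$. We apply Proposition \ref{prop.block} with a constant at most $\ep$, small enough that the metrics $g_v$ have sectional curvatures in $[-1-\ep,-1+\ep]$.

By compactness there is $C_1>s_0$, depending only on $k$ and $\ep$, such that $|y_\sigma|\leq C_1$ and $r_\sigma\leq C_1$ for every $\sigma\in\mathcal E_v$, on all the geodesic segments in $H_v$ given by the proposition. Choose $L_0$ so that
\begin{equation}\label{eq.L0}
L_0>2\max\{R,C_1\}\quad\text{and}\quad C_1e^{-L_0}\leq\operatorname{radius}(B).
\end{equation}
Let $L_\sigma=L_{\bsig}\geq L_0$ be the length of the edge $\sigma$, and define $A_\sigma$ using $L=L_\sigma$.

\medskip
\emph{Step 1: the manifold.} For each vertex $v$ let
\[
D_v=\{p\in H_v:r_\sigma(p)\leq L_\sigma/2\text{ for all }\sigma\in\mathcal E_v\}.
\]
This convex set is bounded by the hyperplanes $\{r_\sigma=L_\sigma/2\}$, which we call its faces. They are at positive distance from each other by Proposition \ref{prop.block} (1). The interior of $D_v$ contains the support of $\phi_v$ and all the segments $\gamma_{\sigma\tau}^{\xi,\eta}$.

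By \eqref{eq.gluing}, $A_\sigma$ takes the face of $\sigma$ to the face of $\bsig$, and it takes the outer side of the first to the inner side of the second. Gluing the sets $D_v$ by these maps gives a hyperbolic manifold $(M,g_0)$ without boundary. It is complete because distinct faces are a definite distance apart. The pieces and their faces are contractible and the dual graph is $G$, so $\pi_1(M)\cong\pi_1(G)$. A closed curve that crosses the faces of $\sigma_1,\dots,\sigma_m$ in this order represents the edge loop $\sigma_1\cdots\sigma_m$.

In the universal cover the faces lift to uniformly separated hyperplanes, whose dual graph is the universal cover of $G$. A path between two orbit points must cross every such hyperplane that separates them. So orbit maps are quasi-isometric embeddings and $M$ is convex cocompact.

The functions $\phi_v$ define $\phi\in C_c^\infty(M)$ with $\|\phi\|_{C^2}\leq\ep$. The metric $g=(1+\phi)g_0$ satisfies $i)$. It is bi-Lipschitz to $g_0$, and hence complete and convex cocompact.

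\medskip
\emph{Step 2: matching the segments.} Consider a non-trivial conjugacy class, represented by the cyclically reduced edge loop $\sigma_1\cdots\sigma_m$. We read indices modulo $m$ and write $L_j=L_{\sigma_j}$. At the terminal vertex $v_j$ of $\sigma_j$, the edges $\bsig_j$ and $\sigma_{j+1}$ are distinct. Given $(\xi_j,\eta_j)_j\in(B\times B)^m$, define
\[
\gamma_j=\gamma^{\xi_j,\eta_j}_{\bsig_j\sigma_{j+1}},\qquad y_j^-=y_{\bsig_j}(\gamma_j(-R)),\qquad y_j^+=y_{\sigma_{j+1}}(\gamma_j(R)).
\]
The vectors $y_j^\pm$ depend continuously on $(\xi_j,\eta_j)$ and have norm at most $C_1$. By \eqref{eq.L0}, the continuous map
\[
(\xi_j,\eta_j)_j\longmapsto\big(e^{-L_j}y^+_{j-1},\ e^{-L_{j+1}}y^-_{j+1}\big)_j
\]
sends $(B\times B)^m$ to itself. By Brouwer's theorem it has a fixed point. For this choice of parameters,
\begin{equation}\label{eq.match}
\xi_j=e^{-L_j}y^+_{j-1}\quad\text{and}\quad\eta_{j-1}=e^{-L_j}y^-_j\qquad\text{for all }j.
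\end{equation}

\medskip
\emph{Step 3: the closed geodesic.} Fix $j$ and write $\sigma=\sigma_j$. Consider the points $p=\gamma_{j-1}(R)$ and $p'=A_\sigma^{-1}(\gamma_j(-R))$ of $H_{v_{j-1}}$. By Proposition \ref{prop.block} and \eqref{eq.gluing}, their coordinates $(x_\sigma,y_\sigma,u_\sigma)$ are
\[
(\eta_{j-1},\,y^+_{j-1},\,R)\quad\text{and}\quad(e^{-L_j}y_j^-,\,e^{L_j}\xi_j,\,L_j-R).
\]
The first two coordinates agree by \eqref{eq.match}. So by (A) there is a gradient segment $\omega_j$ of $u_\sigma$ from $p$ to $p'$, of hyperbolic length $L_j-2R>0$.

Along $\omega_j$ the function $r_\sigma$ is strictly increasing. It starts in $(s_0,L_j/2)$ and ends in $(L_j/2,L_j-s_0)$. Thus $\omega_j$ crosses the face of $\sigma$ exactly once. The part before the crossing lies in $D_{v_{j-1}}\cap\{r_\sigma>s_0\}$, and $A_\sigma$ carries the remaining part into $D_{v_j}\cap\{r_{\bsig}>s_0\}$. Therefore $\omega_j$ defines a path in $M$ that meets no other face and avoids the support of $\phi$. In particular it is a unit speed geodesic for $g$.

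The initial velocity of $\omega_j$ is $\nabla u_\sigma$, which is the final velocity of $\gamma_{j-1}$. By \eqref{eq.gluing}, $A_\sigma$ carries its final velocity to $-\nabla u_{\bsig}$, which is the initial velocity of $\gamma_j$. Hence the concatenation $\omega_1\gamma_1\cdots\omega_m\gamma_m$ is a closed geodesic of $(M,g)$. It represents $\sigma_1\cdots\sigma_m$, and its length is
\[
\sum_{j=1}^m\big((L_j-2R)+2R\big)=\sum_{j=1}^mL_j.
\]
Since $g$ is negatively curved, this is the only closed geodesic in its class. This proves $ii)$.

\medskip
\emph{Step 4: even dimensions.} If $n=2k+2$, then the valences are again at most $k+2$. Construct $(M,g_0,\phi)$ in dimension $2k+1$, with a smaller value of $\ep$. The metric $\hat g_0=\cosh^2(t)g_0+dt^2$ on $M\times\R$ is hyperbolic and convex cocompact. Fix an even function $\chi\in C_c^\infty(\R)$ with $\chi(0)=1$, and let $\hat\phi(p,t)=\phi(p)\chi(t)$.

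The norm $\|\hat\phi\|_{C^2}$ is at most a fixed multiple of $\|\phi\|_{C^2}$, so we can ensure that it is at most $\ep$ and that $(1+\hat\phi)\hat g_0$ satisfies $i)$. The hypersurface $M\times\{0\}$ is the fixed set of the isometry $t\mapsto-t$. It is therefore totally geodesic, and its induced metric is $g$. The closed geodesics from Step 3 remain geodesics in $M\times\R$, which gives $ii)$.
\end{proof}

\subsection{Consequences}
If $\ep$ is small in Theorem \ref{thm.main}, then multiplying $g$ by $1-\ep$ moves its curvatures into a small interval with upper endpoint $-1$. We use this normalization in the proofs of Theorem \ref{thm.arithmetic} and Corollary \ref{cor.zeta}, and rescale the graph accordingly.

\begin{proof}[Proof of Theorem \ref{thm.arithmetic}]
Let $G$ have two vertices joined by three edges of the same large length $L$. All closed geodesics of the resulting manifold have length in $2L\Z$. Item (1) follows from Dal'bo's criterion \cite{dalbo00}. The support of the Bowen--Margulis measure is the non-wandering set, so mixing of this measure would contradict (1). This gives (2). Finally, the counting function in (3) is constant on each interval $[2jL,2(j+1)L)$, whereas $e^{\delta t}/t$ grows across these intervals by a factor tending to $e^{2\delta L}>1$.
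\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.outer}]
A point of $\CV(F_N)$ is represented by a marked metric graph with valences at least $3$. After scaling, its edges are as long as we like. Since $\sum_v(\#\mathcal E_v-2)=2N-2$, all valences are at most $2N$. So Theorem \ref{thm.main} applies with $n=4N-3$, and with $n=3$ if the graph is trivalent. The manifold and the graph induce pseudo metrics on $F_N$ with the same stable translation lengths, and hence the same metric structure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.word}]
The word metric of a free basis defines a point of Outer space, which is Riemannian by Corollary \ref{cor.outer}. Conversely, suppose that a word metric on $\G$ defines a Riemannian structure. Its stable translation lengths are rational with a common denominator \cite[Thm.~III.$\G$.3.17]{BH}, so the corresponding manifold has arithmetic length spectrum. Its limit set, which is homeomorphic to $\partial\G$, is then totally disconnected \cite{bourdon,dalbo00}. Thus $\G$ is virtually free \cite{KB}. Being torsion-free, it is free by Stallings' theorem.
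\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.zeta}]
Let $G$ have two vertices joined by three long edges, chosen so that the lengths of two of its embedded loops have irrational ratio. The resulting manifold has non-arithmetic length spectrum.

Let $W(s)$ be the matrix indexed by oriented edges whose $(\sigma,\tau)$ entry is $e^{-sL_\tau}$ if $\sigma\tau$ is a reduced path, and $0$ otherwise. Since the manifold and the graph have the same marked length spectrum, for large $\operatorname{Re}s$ we have
\[
\zeta(s)=\exp\sum_{m\geq1}\frac{\operatorname{tr}W(s)^m}{m}=\frac1{\det(I-W(s))}.
\]
The entire function $F(s)=\det(I-W(s))$ is not identically zero. By the Perron--Frobenius theorem it vanishes at the abscissa of convergence $\delta$. By simultaneous approximation there are $t_j\to\infty$ with $e^{-it_jL_\tau}\to1$ for all $\tau$. Then $F(s+it_j)\to F(s)$ locally uniformly, and Hurwitz's theorem gives zeros $s_j$ of $F$ with $s_j-it_j\to\delta$.
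\end{proof}

\section{Non-arithmeticity for large critical exponent}\label{sec.large}

Let $X$ and $\G$ be as in Theorem \ref{thm.large}, with no assumption on $\delta$, and let $\Lambda\subset\partial X$ be the limit set. Throughout this section we assume that the length spectrum lies in $c\Z$ for some $c>0$. We will show that $2\delta\leq\kappa(n-1)$. The relations between lengths, cross-ratios and symplectic area that we use go back to Otal \cite{otal}; see also \cite{dalbo99}, and \cite{katok} for the area of small quadrilaterals in contact flows.

\subsection{Cross-ratios and the contact form}
Choose a Busemann function $\beta_\xi$ for each $\xi\in\partial X$. For $\eta\neq\xi$ let $\beta(\eta,\xi)$ be the constant value of $\beta_\eta+\beta_\xi$ on the geodesic from $\eta$ to $\xi$. When $\{\eta,\eta'\}$ and $\{\xi,\xi'\}$ are disjoint, the \emph{cross-ratio}
\[
[\eta,\eta';\xi,\xi']=\beta(\eta,\xi)+\beta(\eta',\xi')-\beta(\eta,\xi')-\beta(\eta',\xi)
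\]
does not depend on these choices, and it is continuous. Let $\gamma_1,\gamma_2$ be hyperbolic isometries with no common fixed point, and write $\ell$ for translation length. Then \cite{otal,dalbo99}
\[
[\gamma_1^-,\gamma_2^-;\gamma_1^+,\gamma_2^+]=\lim_{j\to\infty}\big(\ell(\gamma_1^j\gamma_2^j)-\ell(\gamma_1^j)-\ell(\gamma_2^j)\big).
\]
The pairs $(\gamma^-,\gamma^+)$ of fixed points of hyperbolic elements of $\G$ are dense in $\Lambda\times\Lambda$. Hence all cross-ratios of points of $\Lambda$ lie in $c\Z$.

For $v\in T^1X$ let $v^-$ and $v^+$ be the endpoints of its geodesic. Let $\pi:T^1X\to X$ be the projection, and let $\alpha_v=\langle v,d\pi(\cdot)\rangle$ be the contact form. Fix a vector $v_0$ with $v_0^\pm\in\Lambda$, and a small smooth open disc $\Sigma$ through $v_0$ transverse to the geodesic flow. We identify $\Sigma$ with a ball in $\R^{2m}$, where $m=n-1$.

The form $d\alpha$ is symplectic on $\Sigma$. The subsets of $\Sigma$ on which $v^+$, respectively $v^-$, is constant are the \emph{stable} and \emph{unstable leaves}. They are $C^1$ submanifolds, tangent to continuous, complementary, Lagrangian distributions $E^s$ and $E^u$; see \cite{HIH} for the regularity. Set
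\[
K=\{v\in\Sigma:v^-,v^+\in\Lambda\}.
\]
If the stable leaf of one point of $K$ meets the unstable leaf of another, then the intersection lies in $K$.

\begin{lemma}\label{lem.quad}
Let $\mathcal Q$ be a piecewise $C^1$ quadrilateral in $\Sigma$ with corners in $K$, whose sides lie alternately in unstable and stable leaves. Then $\int_{\mathcal Q}\alpha\in c\Z$.
\end{lemma}

\begin{proof}
On the leaf $\{v^+=\xi\}$ we have $\alpha=d(\beta_\xi\circ\pi)$, and on the leaf $\{v^-=\eta\}$ we have $\alpha=-d(\beta_\eta\circ\pi)$. Let the corners have endpoints $(\eta,\xi)$, $(\eta,\xi')$, $(\eta',\xi')$ and $(\eta',\xi)$, in this order. Adding the integrals over the four sides gives $\int_{\mathcal Q}\alpha=[\eta,\eta';\xi,\xi']$.
\end{proof}

\subsection{The dimension estimate}
Let $K_0$ be the intersection of $K$ with a compact neighborhood of $v_0$ in $\Sigma$.

\begin{proposition}\label{prop.dim}
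The Hausdorff dimension of $K_0$ is at most $m$.
\end{proposition}

\begin{proof}
Let $v_j\in K_0$ converge to $v$, and let $\lambda_j\to0$ be positive. Define $Z_j(w)=(w-v_j)/\lambda_j$, and suppose that the sets $Z_j(K_0\cap\bar B(v_j,\lambda_j))$ converge to $K_\infty$ in the Hausdorff metric. We claim that $K_\infty$ spans an isotropic subspace for $d\alpha_v$.

Take $w,\tilde w\in K_\infty$, and $w_j,\tilde w_j\in K_0$ with $Z_j(w_j)\to w$ and $Z_j(\tilde w_j)\to\tilde w$. We use superscripts $s$ and $u$ for components in $E^s(v)\oplus E^u(v)$. The distributions $E^s$ and $E^u$ are continuous. So after applying $Z_j$, the local leaves through $v_j$, $w_j$ and $\tilde w_j$ converge to affine subspaces parallel to $E^s(v)$ or $E^u(v)$, in the $C^1$ topology on compact sets.

Consider the unstable leaves through $v_j$ and $\tilde w_j$, and the stable leaves through $v_j$ and $w_j$. By transversality, for large $j$ they carry a quadrilateral $\mathcal Q_j$ with corners in $K$, such that the sides of $Z_j(\mathcal Q_j)$ converge in $C^1$ to those of the parallelogram with corners $0,w^u,w^u+\tilde w^s,\tilde w^s$. Expand $\alpha$ to first order at $v_j$. The constant term integrates to zero over a closed curve, and the remainder contributes $O(\lambda_j^3)$. Hence
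\[
\lambda_j^{-2}\int_{\mathcal Q_j}\alpha\longrightarrow d\alpha_v(w^u,\tilde w^s).
\]
The integrals tend to $0$ and lie in $c\Z$ by Lemma \ref{lem.quad}, so they vanish for large $j$. Thus $d\alpha_v(w^u,\tilde w^s)=0$. Exchanging $w$ and $\tilde w$ gives $d\alpha_v(w^s,\tilde w^u)=0$. Since $E^s(v)$ and $E^u(v)$ are Lagrangian, we get $d\alpha_v(w,\tilde w)=0$, as claimed. In particular $K_\infty$ lies in a subspace of dimension $m$.

Fix $0<\theta<1/4$. By the claim and compactness, there is $\lambda_0>0$ such that for all $v\in K_0$ and $\lambda\leq\lambda_0$, the set $K_0\cap\bar B(v,\lambda)$ lies within $\theta\lambda$ of an affine $m$-plane. A $4\theta\lambda$-separated subset of this set projects to a $2\theta\lambda$-separated subset of a ball of radius $\lambda$ in that plane. Therefore $K_0\cap\bar B(v,\lambda)$ is covered by at most $C_m\theta^{-m}$ balls of radius $4\theta\lambda$ centered in $K_0$, where $C_m$ depends only on $m$. Iterating this covering gives
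\[
\dim_HK_0\leq\frac{\log(C_m\theta^{-m})}{\log(1/(4\theta))}.
\]
The right-hand side tends to $m$ as $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.large}]
We keep the assumption that the spectrum is arithmetic. Fix $o\in X$ and equip $\partial X$ with the metric $e^{-(\xi|\eta)_o}$, where $(\cdot|\cdot)_o$ is the Gromov product \cite{bourdon}. For this metric the conical limit set has Hausdorff dimension $\delta$ \cite{BJ,paulin}, so $\dim_H\Lambda\geq\delta$. The group $\G$ acts minimally on $\Lambda$ by bi-Lipschitz maps. Hence every non-empty open subset of $\Lambda$ has dimension at least $\delta$.

The image of $K_0$ under the endpoint map $v\mapsto(v^-,v^+)$ contains the product of two such subsets. By the inequality $\dim_H(Y\times Y')\geq\dim_HY+\dim_HY'$ \cite{howroyd}, this image has dimension at least $2\delta$.

By the Jacobi equation and the curvature bound, the time-$t$ geodesic flow has derivative of norm $O(e^{\kappa|t|})$. So if $v,w\in K_0$ are at small distance $\lambda$, then their geodesics stay a bounded distance apart for $|t|\leq\kappa^{-1}\log(1/\lambda)$. It follows that $(v^\pm|w^\pm)_o\geq\kappa^{-1}\log(1/\lambda)-O(1)$. Thus the endpoint map is H\"older continuous on $K_0$ with exponent $1/\kappa$. Proposition \ref{prop.dim} now gives
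\[
2\delta\leq\kappa\dim_HK_0\leq\kappa(n-1).\qedhere
\]
\end{proof}

\section{Some questions}\label{sec.questions}

Our construction uses cutoff functions, so the metrics it produces are not real analytic.

\begin{question}
Is there a non-elementary real analytic manifold of pinched negative curvature with arithmetic length spectrum?
\end{question}

We do not know whether the threshold in Theorem \ref{thm.large} is sharp.

\begin{question}
In dimension $n$, and with curvature arbitrarily close to $-1$, how large can the critical exponent of a manifold with arithmetic length spectrum be?
\end{question}

The dimension in Corollary \ref{cor.outer} grows with the valence because \eqref{eq.tangent} asks for pairwise tangent horoballs. This constraint may disappear if we give up tight pinching.

\begin{question}
Is every point of $\CV(F_N)$ Riemannian of dimension $3$? Are the Riemannian metric structures dense in $\scrD_{F_N}$ for the symmetrized Thurston metric?
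\end{question}

\end{document}
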